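\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Gaussian Polytopes and the Regular Simplex]{Gaussian Polytopes, Comparison of Intrinsic Volumes, and Extremality of the Regular Simplex}
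\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a simplex in the unit ball of $\R^d$, and let $\Delta$ be a regular simplex inscribed in this ball. We prove that their intrinsic volumes satisfy
\[
V_k(S)\leqslant V_k(\Delta)\qquad\text{for all}\quad C(\log d)^C\leqslant k\leqslant d,
\]
with equality only if $S$ is congruent to $\Delta$. Here $C$ is an absolute constant. The inequality was known for the volume and the surface area. For $k=1$ it is the simplex mean width conjecture, recently proved by Mulgund. For the remaining small $k$ we obtain it up to the factor $\sqrt e$.

We also extend the Sudakov--Fernique inequality from the first intrinsic volume to all of them. In particular, shortening the edges of a simplex without obtuse dihedral angles increases none of its intrinsic volumes.
\end{abstract}

\maketitle

\section{Main results}

\subsection{Simplices in a ball}
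Denote by $V_k$ the $k$-th intrinsic volume (see Sect.~\ref{tools}), and by $\Delta$ a regular simplex inscribed in the unit ball of $\R^d$, $d\geqslant3$. Let $\bv_1,\dots,\bv_{d+1}$ be arbitrary points of this ball, and put $S=\conv\{\bv_1,\dots,\bv_{d+1}\}$.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that for $C(\log d)^C\leqslant k\leqslant d$,
\begin{equation}\label{ineq}
V_k(S)\leqslant V_k(\Delta).
\end{equation}
Equality holds only if $S$ is a regular simplex inscribed in the ball.
\end{theorem}

Inequality \eqref{ineq} is classical for $k=d$ and is due to Tanner \cite{Ta} for $k=d-1$. For $k=1$ it is the simplex mean width conjecture, whose history can be found in \cite{KLZ}. Mulgund \cite{Mu1} proved this conjecture in 2026 and then strengthened it to a stochastic domination of Gaussian maxima \cite{Mu2}. We know of no earlier result for $3\leqslant k\leqslant d-2$. Our proof does not use \cite{Mu1,Mu2}.

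For smaller $k$ our method falls short of \eqref{ineq}, but only by a bounded factor.

\begin{proposition}\label{rough}
For all $1\leqslant k\leqslant d$,
\[
V_k(S)\leqslant\left(\frac{k+1}{k}\cdot\frac d{d+1}\right)^{k/2}V_k(\Delta)<\sqrt e\,V_k(\Delta).
\]
\end{proposition}

{\bf Open problem:} to remove the lower bound on $k$ in Theorem~\ref{main}.

\subsection{Connection with Gaussian polytopes}
Kabluchko and Zaporozhets \cite{KZ1} expressed expected Gaussian determinants through intrinsic and mixed volumes of ellipsoids. They compared this with Sudakov's formula \cite{Su}, which expresses an expected Gaussian supremum through $V_1$. For intrinsic volumes, both are cases of Tsirelson's formula \cite{Ts} (see also \cite{KZ2}): if $M$ is a $k\times d$ matrix with independent standard Gaussian entries and $K\subset\R^d$ is compact and convex, then
\begin{equation}\label{tsirelson}
\E\Vol_k(MK)=\frac{k!\,\kappa_k}{(2\pi)^{k/2}}V_k(K),
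\end{equation}
where $\kappa_k$ is the volume of the unit ball of $\R^k$. So Theorem~\ref{main} can be restated as follows.

\begin{corollary}
Let $C(\log d)^C\leqslant k\leqslant d$. Take a $k\times(d+1)$ matrix whose rows are independent copies of a centered Gaussian vector with unit variances. The expected volume of the convex hull of its columns is maximal if and only if all correlations of this vector equal $-1/d$.
\end{corollary}

\subsection{A Sudakov--Fernique inequality for intrinsic volumes}
The Sudakov--Fernique inequality \cite{Su,Fe} says that $V_1$ of a simplex does not increase when its edges are shortened. For $V_k$ the edges have to be replaced by the $k$-faces.

\begin{theorem}\label{SF}
Let $P\subset\R^d$ be a non-degenerate simplex, $U:\R^d\to\R^d$ a linear map, and $1\leqslant k\leqslant d$. Suppose that for every $k$-face of $P$, the restriction of $U$ to the $k$-dimensional subspace parallel to this face has Hilbert--Schmidt norm at most $\sqrt k$. Then
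\[
V_k(UP)\leqslant V_k(P).
\]
\end{theorem}

For $k=1$ this is the Sudakov--Fernique inequality. For $k=d$ it is the inequality between the determinant and the trace. The case when $U$ is a contraction of the whole space was known, for all convex bodies; see \cite{PP}.

\begin{corollary}\label{acute}
For a non-degenerate simplex $P=\conv\{\bu_1,\dots,\bu_{d+1}\}$ the following are equivalent:
\begin{itemize}
\item[(a)] $P$ has no obtuse dihedral angle;
\item[(b)] $V_k(\conv\{\bv_1,\dots,\bv_{d+1}\})\leqslant V_k(P)$ for all $k$ and all points $\bv_i$ such that $|\bv_i-\bv_j|\leqslant|\bu_i-\bu_j|$ for all $i,j$.
\end{itemize}
\end{corollary}

Thus, among simplices of a given diameter, the regular one maximizes every intrinsic volume. A simplex with pairwise orthogonal edges $\bu_{i+1}-\bu_i$ also satisfies (a). Together with \eqref{tsirelson} and monotone convergence this gives the following.

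\begin{corollary}
Let $X_1,\dots,X_k$ be independent copies of a continuous centered Gaussian process on $[0,1]$ with $\E(X_1(t)-X_1(s))^2\leqslant|t-s|$. Then the expected volume of the convex hull of the path of $(X_1,\dots,X_k)$ is at most that for the standard Brownian motion in $\R^k$.
\end{corollary}

\section{Some tools from geometry}\label{tools}
Standard facts about intrinsic volumes can be found in \cite{Sc}. From now on $N=d+1$. We write $\be_1,\dots,\be_N$ for the standard basis of $\R^N$, $\one$ for a vector of ones, $J=\one\one^\top$, and $\|\cdot\|$ for the Hilbert--Schmidt norm. For a set $E\subset\{1,\dots,N\}$ we abbreviate $E\cup\{l\}$ and $E\setminus\{l\}$ to $E+l$ and $E-l$.

\subsection{Faces of a simplex}
Let $\bu_1,\dots,\bu_N$ be a basis of $\R^N$ with Gram matrix $R$, and let $P$ be its convex hull. We identify a set $E$ of $n\geqslant2$ indices with the corresponding face of $P$. Denote by $\gamma(E)$ its external angle, and put
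\[
w(E)=(n-1)!\Vol_{n-1}(E),\qquad \theta(E)=(2\pi)^{-(n-1)/2}w(E)\gamma(E).
\]
For any polytope, $V_k$ is the sum of the volumes of the $k$-faces weighted by their external angles. Hence
\begin{equation}\label{sum}
\sum_{|E|=n}\theta(E)=\frac{(n-1)!}{(2\pi)^{(n-1)/2}}V_{n-1}(P).
\end{equation}

Let $\Pi_E$ be the orthogonal projection onto the space $W_E$ of vectors which are supported on $E$ and have zero sum. Let $L_E$ be the Moore--Penrose inverse of $\Pi_ER\Pi_E$. It is the Gram matrix of the gradients of the barycentric coordinates of the face. We have $w(E)^2=n\det(\Pi_ER|_{W_E})$, and $L_ER\omega=\omega$ for $\omega\in W_E$. If $G=E+l$, then $(L_G)_{ll}^{-1/2}$ is the height of $G$ over $E$, so $w(E)^2=(L_G)_{ll}\,w(G)^2$.

For any $\ba\in\R^N$, the vector $\ba-RL_E\ba$ is constant on $E$. On $G=E+l$ it therefore has the form $c\one+c_l\be_l$. Applying $L_G$, we find
\begin{equation}\label{schur}
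c_l=\frac{(L_G\ba)_l}{(L_G)_{ll}},\qquad L_E=L_G-\frac{L_G\be_l\be_l^\top L_G}{(L_G)_{ll}}.
\end{equation}

\subsection{External angles as Gaussian integrals}
Let $g$ be a standard Gaussian vector in $\R^N$, and let $p$ be the density of $(g\cdot\bu_i)_{i\leqslant N}$. Consider the cone
\[
C_E=\{\bt\in\R^N:\ t_i=\max\nolimits_jt_j\text{ for all }i\in E\},
\]
with the Lebesgue measure in the coordinates $\max_jt_j$ and $t_l$, $l\notin E$. Conditioning $g$ to be orthogonal to the face gives $\theta(E)=w(E)^2\int_{C_E}p$.

For a Schwartz function $f$ we have $\int_{C_E}\one\cdot\nabla f=0$, and $\int_{C_E}\partial_lf=\int_{C_{E+l}}f$ for $l\notin E$. So, by \eqref{schur},
\begin{equation}\label{parts}
w(E)^2\int_{C_E}(\ba-RL_E\ba)\cdot\nabla f=\sum_{l\notin E}w(E+l)^2(L_{E+l}\ba)_l\int_{C_{E+l}}f.
\end{equation}
Define the linear functional $I_E(\ba)=w(E)^2\int_{C_E}\ba\cdot\nabla p$. For $\omega\in W_E$ the function $R\omega\cdot\nabla p=-(\omega\cdot\bt)p$ vanishes on $C_E$. Therefore
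\begin{equation}\label{exact}
I_E(R\omega)=0,\qquad I_E(\ba)=\sum_{l\notin E}\theta(E+l)(L_{E+l}\ba)_l .
\end{equation}
On the other hand, $-I_E(\ba)/\theta(E)$ is the mean of a centered Gaussian variable of variance at most $\ba^\top R^{-1}\ba$, conditioned on an event of probability $\gamma(E)$. Jensen's inequality for the exponential function gives
\begin{equation}\label{mean}
|I_E(\ba)|\leqslant\theta(E)\sqrt{2\,\ba^\top R^{-1}\ba\,\log(1/\gamma(E))}.
\end{equation}

\subsection{A weighted Schl\"afli formula}
Now let $R$ depend on a parameter $s$, with derivative $A$. Put $m=k+1$ and
\[
\mu(F)=\frac d{ds}\log w(F)^2=\tr(L_FA).
\]
Given a function $\varphi$ on $m$-sets which does not depend on $s$, define for $|E|=m+1$
\[
\omega_E=L_E\sum_{j\in E}\varphi(E-j)\be_j .
\]

\begin{proposition}\label{schlafli}
We have
\[
2\frac d{ds}\sum_{|F|=m}\varphi(F)\theta(F)=\sum_{|F|=m}\mu(F)\varphi(F)\theta(F)+\sum_{|E|=m+1}I_E(A\omega_E).
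\]
For constant $\varphi$ the last sum vanishes.
\end{proposition}

\begin{proof}
By the heat equation, $2\partial_sp=\sum_iA\be_i\cdot\nabla\partial_ip$. On $C_F$ we have
\[
\sum_iRL_FA\be_i\cdot\nabla\partial_ip=-\sum_i\partial_i\big((L_FA\be_i\cdot\bt)p\big)=-\mu(F)p.
\]
Summing \eqref{parts} with $\ba=A\be_i$ and $f=\partial_ip$ over $i$, we get
\[
2w(F)^2\int_{C_F}\partial_sp=-\mu(F)\theta(F)+\sum_{j\notin F}I_{F+j}(AL_{F+j}\be_j).
\]
Add the contribution $2\mu(F)\theta(F)$ of the factor $w(F)^2$, multiply by $\varphi(F)$ and sum over $F$. The last claim holds because $L_E\one=0$.
\end{proof}

The case of constant $\varphi$ is not new. It is one of the higher Schl\"afli formulas, see Schlenker and Souam \cite{SS}; for a related formula in terms of Minkowski tensors see \cite[Lemma~2.4]{Da}. The interpolation of covariances goes back to Slepian \cite{Sl}.

\section{Proofs}

\subsection{Proofs of Theorem~\ref{SF}, Corollary~\ref{acute} and Proposition~\ref{rough}}
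Let $Q$ and $Q'$ be the Gram matrices of the vertices of $P$ and of their images. The matrix $R=(1-s)Q+sQ'+J$ is positive definite for $0\leqslant s<1$. At $s=0$ and $s=1$ it defines polytopes congruent to $P$ and $UP$. At $s=0$, the number $\tr(L_FQ')$ is the squared Hilbert--Schmidt norm from Theorem~\ref{SF}, so $\mu(F)=\tr(L_FQ')-k\leqslant0$. Since $\log\det$ is concave, $\mu(F)\leqslant0$ for all $s$. Theorem~\ref{SF} follows from Proposition~\ref{schlafli} with $\varphi=1$ and the continuity of $V_k$.

Condition (a) of Corollary~\ref{acute} means that the off-diagonal entries of $L_{\{1,\dots,N\}}$ are nonpositive. By \eqref{schur} every $L_F$ inherits this property (an observation of Fiedler \cite{Fi}). Under the assumption in (b) we then have
\[
\tr(L_FQ')=-\sum_{i<j}(L_F)_{ij}|\bv_i-\bv_j|^2\leqslant\tr(L_FQ)=k,
\]
and Theorem~\ref{SF} applies. Conversely, if the entry $(i,j)$ of $L_{\{1,\dots,N\}}$ is positive, the same identity shows that slightly shortening the edge $ij$ alone increases the volume.

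Let $\Delta_0=\conv\{\be_1,\dots,\be_N\}$, which is congruent to $\sqrt{d/N}\,\Delta$. For a simplex congruent to $\sqrt{m/k}\,\Delta_0$ we have $L_F=\frac km\Pi_F$. If $Q'$ is the Gram matrix of points of the unit ball, then $\tr(\Pi_FQ')\leqslant m$. By Theorem~\ref{SF},
\begin{equation}\label{rough0}
V_k(S)\leqslant(1+1/k)^{k/2}V_k(\Delta_0),
\end{equation}
which is Proposition~\ref{rough}.

\subsection{Proof of Theorem~\ref{main}. The interpolation}
Let $Q$ be the Gram matrix of $\bv_1,\dots,\bv_N$ with its diagonal entries raised to $1$. It is the Gram matrix of unit vectors whose convex hull $S'$ projects orthogonally onto $S$, so $V_k(S)\leqslant V_k(S')$. Put
\[
R_1=\frac{dQ+J}N,\qquad A=R_1-I,\qquad R_s=I+sA,\quad 0\leqslant s\leqslant1.
\]
The matrices $R_s$ have unit diagonal, and $R_1-J/N$ is positive semidefinite. The polytope $P_s$ with Gram matrix $R_s$ interpolates between $\Delta_0$ and a copy of $\sqrt{d/N}\,S'$. If $A=0$, then $0=\one^\top Q\one=|\sum\bv_i|^2+\sum(1-|\bv_i|^2)$, so $S$ is regular and inscribed. Therefore it suffices to derive a contradiction from the assumption
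\begin{equation}\label{contra}
A\ne0,\qquad V(1)\geqslant1,\qquad\text{where }V(s)=V_k(P_s)/V_k(P_0).
\end{equation}

Apply Sect.~\ref{tools} to $R_s$. Let $\Theta$ be the sum \eqref{sum} for $n=m$ and $s=0$. Write
\[
\av{f}_n=\frac1\Theta\sum_{|E|=n}f(E)\theta(E),\qquad \av f=\av f_m,\qquad \Phi(\varphi)=\frac1\Theta\sum_{|E|=m+1}I_E(A\omega_E).
\]
These quantities depend on $s$, and empty sums are zero. Then $V=\av1$ and
\begin{equation}\label{ode}
2\av\varphi'=\av{\mu\varphi}+\Phi(\varphi),\qquad 2V'=\av\mu .
\end{equation}

Let $A_E$ be the principal submatrix of $A$ indexed by $E$. The following quantities do not depend on $s$:
\[
x(E)=-\frac{\one^\top A_E\one}m,\quad \br(E)=A_E\one,\quad y(E)=\|A_E\|,\quad h(E)=\|\Pi_EA\Pi_E\|.
\]
Note that $x(E)\leqslant|E|/m$ and $h\leqslant y\leqslant|E|$. For $B\geqslant1$ put
\[
\chi_B=(1-y^2/B^2)_+^3,\qquad Z=1-\chi_1,\qquad Y=\min(y^2,y),\qquad\rho=\frac{3x}{3-2x}.
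\]
Thus $\min(y^2,1)\leqslant Z\leqslant3\min(y^2,1)$. For an $m$-set $F$ let $\nu_1,\dots,\nu_k$ be the eigenvalues of $\Pi_FA\Pi_F$ on $W_F$, and define
\[
b(F)=s\sum_i\frac{\nu_i^2}{1+s\nu_i}+x\rho .
\]
On $m$-sets we have $-\frac32<\rho\leqslant3$, $\rho-x=\frac23x\rho\geqslant0$ and $x+\frac16x\rho\leqslant2$. Since $\sum\nu_i=x$,
\begin{equation}\label{mu}
\mu=\sum_i\frac{\nu_i}{1+s\nu_i}=x-(b-x\rho),\qquad\text{so}\qquad\mu\leqslant1,\quad\mu\leqslant2-b/6 .
\end{equation}

The plan is as follows. By \eqref{mu}, only the linear term $x$ can make $V$ grow. At $s=0$ its mean is nonpositive. Later the weight moves between the faces, at the rate measured by $\Phi$. But $x$ changes little when a vertex is exchanged, and we show that the resulting gain is smaller than the loss $\int\av b\,ds$.

{\it Conventions.} Put $\Lambda=\log N$. We write $f\lesssim g$ if $f\leqslant Cg$, and $f\prec g$ if $f\leqslant\Lambda^Cg$, where $C$ denotes varying absolute constants. We assume that $N\geqslant C_0$ and $m\geqslant\Lambda^{C_0}$. The constant $C_0$ is chosen last, and no other constant depends on it.

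At $s=0$ the average $\av\cdot$ is the expectation $\E$ over a uniformly random $m$-set. Put
\[
q=\E y^2=\frac{m(m-1)}{N(N-1)}\|A\|^2>0,\qquad \sigma=-\E x=\frac{m-1}{N(N-1)}\one^\top(R_1-J/N)\one\geqslant0.
\]
The letter $\eta$ stands for any quantity not exceeding $N^Ce^{-\Lambda^2/4}q$. Since $q\leqslant N^2$, we always have $\eta\leqslant\min(q,1)/N$.

Let $s_*=1$ if $\|A\|\leqslant1/2$, and $s_*=1-N^{-5}$ otherwise. In both cases $1-s_*\leqslant q/N$. We consider only $s\in[0,s_*]$. Let $\eps=\eps(s)$ be the smallest eigenvalue of $R_s$. It is affine and decreasing, $\eps(0)=1$, and
\begin{equation}\label{eps}
\eps\geqslant\max(1-s,N^{-5}),\qquad\int_0^s\eps^{-2}\leqslant\frac1{\eps(s)},\qquad\int_0^{s_*}\eps^{-1}\lesssim\Lambda.
\end{equation}
Let $\lambda(E)\leqslant1/\eps$ be the largest eigenvalue of $L_E$. It is large when the face is nearly degenerate. Put
\[
T=\Lambda^4,\qquad\lambda^\sharp=\lambda\,\ind\{\lambda>T\},\qquad y_0=8\sqrt m\,\Lambda.
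\]
If $\lambda(E)>2$ for some $E$, then $s>1/2$ and $q\gtrsim N^{-2}$.

\subsection{Proof of Theorem~\ref{main}. Faces of higher dimension}
In this subsection we estimate $\Phi$ by sums over $(m+1)$-sets and $(m+2)$-sets, and then pass back to $m$-sets.

The vertices of $P_s$ are unit vectors, so all heights are at most $2$. Hence $(L_G)_{ll}\geqslant1/4$ for $l\in G$, and $\theta\leqslant\gamma$. Treating the cases $\theta(E)\geqslant N^{-5m}$ and $\theta(E)<N^{-5m}$ separately, we get from \eqref{mean}
\begin{equation}\label{mean2}
|I_E(\ba)|\lesssim\frac{|\ba|}{\sqrt\eps}\big(\sqrt{m\Lambda}\,\theta(E)+N^{-4m}\big).
\end{equation}
Comparing $\Delta_0$ with one of its $k$-faces gives $\Theta\geqslant N^{-m}$. Take $\ba=-\sum_{i\in E}\be_i$ in \eqref{exact} and \eqref{mean2}, multiply by $f(E)\geqslant0$ and sum over $E$. For $n=m,m+1$ this gives
\begin{equation}\label{down}
\Big\langle\frac1m\sum_{l\in G}(L_G)_{ll}f(G-l)\Big\rangle_{n+1}\lesssim\sqrt{\Lambda/\eps}\,\big(\av f_n+N^{-m}\max f\big).
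\end{equation}

We also need to know how $\lambda$ changes when a vertex is removed. Let $L=L_G$, $\lambda=\lambda(G)$, and let $\bc$ be a unit eigenvector of $L$ for $\lambda$. Put $L'=L-\lambda\bc\bc^\top$ and $K=\Pi_GR_s\Pi_G$. Then $K^{1/2}L'^{1/2}=\Pi_G-\bc\bc^\top$ and $K_{ll}\leqslant4$. By the Cauchy--Schwarz inequality, $L'_{ll}\geqslant1/16$ if $l\in G$ and $c_l^2\leqslant1/4$. By \eqref{schur},
\[
\lambda\geqslant\lambda(G-l)\geqslant\bc^\top L_{G-l}\bc=\lambda L'_{ll}/L_{ll}.
\]
So for such $l$,
\begin{equation}\label{remove}
L_{ll}\,\lambda(G-l)\geqslant\frac{\lambda(G)}{16},\qquad0\leqslant\frac1{\lambda(G-l)}-\frac1{\lambda(G)}\leqslant16c_l^2.
\end{equation}

\begin{lemma}\label{levels}
If $f=h\sqrt Z$ or $f=h\sqrt Y\,\ind\{y\leqslant y_0\}$, then $\av f_{m+2}\lesssim(\Lambda/\eps)\av f+\eta$. Moreover,
\[
\av{\lambda^\sharp}_{m+i}\lesssim(\Lambda/\eps)^{i/2}\av b+\eta,\qquad i=1,2.
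\]
\end{lemma}

\begin{proof}
Let $H=\Pi_GA\Pi_G$. The space $W_{G-l}$ is the hyperplane in $W_G$ orthogonal to $\Pi_G\be_l$. Hence $h(G-l)^2\geqslant h(G)^2-4|H\be_l|^2$, and $h(G-l)\geqslant h(G)/2$ for all but a bounded number of $l\in G$. Likewise $y(G)\geqslant y(G-l)\geqslant y(G)/2$ for all but a bounded number of $l$. Thus $f(G)\lesssim f(G-l)$ for at least half of the indices $l$. Since $\max f\lesssim\|A\|^2\leqslant N^2q$, the first claim follows by applying \eqref{down} twice.

For at least half of the indices $l\in G$ we have $c_l^2\leqslant2/m$. For these, \eqref{remove} shows that $\lambda(G)>T'$ implies $\lambda(G-l)>T'/2$, provided $T'\leqslant T$. By \eqref{down} and the first inequality in \eqref{remove},
\[
\av{\lambda^\sharp}_{m+i}\lesssim(\Lambda/\eps)^{i/2}\av{\lambda\,\ind\{\lambda>T/4\}}+\eta.
\]
If an $m$-set has $\lambda=(1+s\nu_j)^{-1}>4$, then $b\geqslant s\nu_j^2\lambda\gtrsim\lambda$.
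\end{proof}

\begin{lemma}\label{rare}
For $s\geqslant1/4$ and $n=m+1,m+2$ we have $\av{\ind\{y>y_0\}}_n\leqslant\eta$.
\end{lemma}

\begin{proof}
We may assume that some $n$-set has $y>y_0$, so that $q\gtrsim N^{-2}$. Let $\bu_i$ be the vertices of $P_s$. If $y(E)>y_0$, then $\sum_{i\in E}(\bu_i\cdot\bu_j)^2>\Lambda^2$ for some $j$. Fix $j$, put $a_i=\bu_i\cdot\bu_j$, and consider the polytope
\[
P'=\Big\{\sum_i\pi_i\bu_i:\ \pi_i\geqslant0,\ \sum_i\pi_i=1,\ \sum_i\pi_ia_i^2\geqslant\Lambda^2/n\Big\}.
\]
If $\sum_{i\in E}a_i^2>\Lambda^2$, then $P'$ coincides with $P_s$ near the centroid of the face $E$. A half-space containing the centroid of a convex body contains at least $1/e$ of its volume \cite{Gr}. So $E\cap P'$ is a face of $P'$ with the same external angle as $E$ and at least $1/e$ of its volume. Hence all these faces together contribute at most $eV_{n-1}(P')$ to $V_{n-1}(P_s)$.

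Write $\bu_i=a_i\bu_j+(1-a_i^2)^{1/2}\hat\bu_i$, where $\hat\bu_i\perp\bu_j$, $|\hat\bu_i|\leqslant1$ and $\hat\bu_j=0$. Let $\hat S$ be the convex hull of the $\hat\bu_i$. By Jensen's inequality,
\[
P'\subset[-\bu_j,\bu_j]+(1-\Lambda^2/n)^{1/2}\hat S.
\]
The two summands are orthogonal, so \eqref{rough0} gives
\[
V_{n-1}(P')\leqslant e^{-\Lambda^2/4}\big(V_{n-1}(\hat S)+2V_{n-2}(\hat S)\big)\lesssim e^{-\Lambda^2/4}\big(V_{n-1}(\Delta_0)+V_{n-2}(\Delta_0)\big).
\]
At $s=0$ we have $\av1_n+\av1_{n-1}\lesssim\Lambda$ by \eqref{down}. It remains to use \eqref{sum} and to sum over $j$.
\end{proof}

For a function $\varphi$ defined on sets of size close to $m$, put
\[
\delta_j\varphi(G)=\varphi(G-j)-\varphi(G),\qquad|\nabla\varphi|^2=\sum_{j\in G}(\delta_j\varphi)^2+\sum_{j,l\in G,\ j\ne l}(\delta_j\delta_l\varphi)^2 .
\]

\begin{lemma}\label{flux}
If $|\varphi|\leqslant N^C$, then
\[
|\Phi(\varphi)|\lesssim T^3\av{(h+\lambda^\sharp)|\nabla\varphi|}_{m+2}+\sqrt{m\Lambda/\eps}\,\av{|\omega_E|\,\ind\{\lambda>T\}}_{m+1}+\eta .
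\]
\end{lemma}

\begin{proof}
Let $\zeta=\min\{1,(2T/\lambda-1)_+\}$. It equals $1$ for $\lambda\leqslant T$ and $0$ for $\lambda\geqslant2T$. Split each term $I_E(A\omega_E)$ into two parts with weights $1-\zeta(E)$ and $\zeta(E)$.

If $\zeta(E)<1$, then $s>1/2$, and $I_E(A\omega_E)=-I_E(\omega_E)/s$ by \eqref{exact}. By \eqref{mean2}, the first parts give the last two terms of the bound.

By \eqref{exact}, the second parts add up to $\av\Xi_{m+2}$, where
\[
\Xi(G)=\sum_{l\in G}\zeta_l\,(LH\omega_{G-l})_l,\qquad\zeta_l=\zeta(G-l),\quad L=L_G,\quad H=\Pi_GA\Pi_G .
\]
Here $\omega_{G-l}=L_{G-l}(\bz+\bz^l)$ with $\bz=(\delta_j\varphi(G))_{j\in G}$ and $\bz^l=(\delta_j\delta_l\varphi(G))_{j\in G-l}$. By \eqref{remove}, which fails for at most four indices, $\sum_l|\zeta_l-\zeta(G)|\lesssim T$.

Suppose that $\lambda(G)\leqslant2T$. Using \eqref{schur} and $\one^\top L=0$, we write
\[
\Xi=\sum_l(\zeta_l-\zeta(G))(LHL\bz)_l-\sum_l\zeta_l\frac{(LHL)_{ll}(L\bz)_l}{L_{ll}}+\sum_l\zeta_l\,HL\be_l\cdot L_{G-l}\bz^l .
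\]
By the Cauchy--Schwarz inequality, each sum is $\lesssim T^3h|\nabla\varphi|$ in absolute value.

Suppose that $\lambda(G)>2T$. Then $\sum_l\zeta_l\lesssim T$, and $|\omega_{G-l}|\lesssim T|\nabla\varphi|$ whenever $\zeta_l\ne0$. Since $LH\omega=(\omega-L\omega)/s$ on $W_G$, we get $|\Xi|\lesssim T^2\lambda|\nabla\varphi|$.
\end{proof}

For $s\leqslant1/2$ all faces have $\lambda\leqslant2$. So Lemmas~\ref{levels} and~\ref{flux} show that if $|\varphi|\leqslant N^C$ and $|\nabla\varphi|\lesssim\beta\sqrt Z$ with a number $\beta\leqslant N^C$, then
\begin{equation}\label{early}
|\Phi(\varphi)|\prec\beta\av{h\sqrt Z}+\eta,\qquad s\leqslant1/2 .
\end{equation}

\subsection{Proof of Theorem~\ref{main}. Estimates for a single face}
Let $m\leqslant|E|\leqslant m+2$, and put $\alpha_j=\sum_{i\in E}A_{ij}^2$ for $j\in E$. The matrix $I+A_E$ is positive semidefinite, has unit diagonal, and has operator norm at most $1+y$. Also $\one^\top(I+A_E)\one=|E|-mx$. Therefore
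\begin{equation}\label{rows}
\alpha_j\leqslant1+y,\qquad r_j^2\lesssim m(1+|x|),\qquad|\br|^2\lesssim m(1+y)(1+|x|).
\end{equation}
Clearly $|\br|^2\leqslant|E|y^2$. Put $\psi=y^2-2|\br|^2/m$. On $m$-sets,
\begin{equation}\label{hb}
h^2=\psi+x^2,\qquad|\psi|\leqslant y^2,\qquad|x|\leqslant y,\qquad b\geqslant\frac{sh^2}{1+sh}+x\rho .
\end{equation}
By \eqref{rows} and \eqref{hb}, $y\lesssim1+h+|x|\lesssim1+b/s$. Hence, on $m$-sets,
\begin{equation}\label{budget}
h\sqrt Z\lesssim b+\sqrt{bZ/s},\qquad Y\lesssim Z+b/s,\qquad1-\chi_B\lesssim\min(Z,Y/B).
\end{equation}

\begin{lemma}\label{grad}
Let $1\leqslant B\leqslant\sqrt m$. On sets of size $m+1$ and $m+2$,
\[
|\nabla\rho|\lesssim\sqrt{Y/m},\qquad|\nabla\chi_B|+|\nabla(\rho\chi_B)|\lesssim\sqrt{Z/B},\qquad|\nabla(\psi\chi_B)|\lesssim B^2\sqrt Z .
\]
\end{lemma}

\begin{proof}
For a smooth function $f$ of a set function $t$ we have $|\delta_jf(t)|\leqslant\sup|f'|\,|\delta_jt|$ and
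\[
|\delta_j\delta_lf(t)|\leqslant\sup|f''|\,|\delta_jt||\delta_lt|+\sup|f'|\,|\delta_j\delta_lt|.
\]
The suprema are over an interval containing $t+\delta_jt+\delta_lt$ and the values of $t$ involved.

For $t=x$ we have $\delta_jx=2r_j/m$ and $\delta_j\delta_lx=-2A_{jl}/m$. The interval has bounded length and lies in $(-\infty,5/4]$. On it, the first two derivatives of $3x/(3-2x)$ are $\lesssim(1+|x|)^{-2}$. Thus $|\nabla\rho|\lesssim a+a^2+y/m$, where $a=|\br|/(m+m|x|)$. By \eqref{rows}, $a^2\lesssim Y/m\lesssim1$, and the first bound follows.

For $t=y^2$ we have $\delta_jt=-2\alpha_j$ and $\delta_j\delta_lt=2A_{jl}^2$. If $y(G-j-l)<B$, then $y(G)^2\leqslant B^2+4(1+y(G))$, so $y(G)\leqslant5B$. Hence the three remaining gradients vanish unless $y\leqslant5B$. In that case $y\lesssim B\sqrt Z$, $Y\lesssim BZ$ and $\sum\alpha_j^2\lesssim By^2$. So $|\nabla\chi_B|\lesssim B^{-3/2}y\lesssim\sqrt{Z/B}$. Further,
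\[
\delta_j|\br|^2=\alpha_j-r_j^2-2(A_G\br)_j,\qquad\delta_j\delta_l|\br|^2=2A_{jl}(r_j+r_l-A_{jl})+2(A_G^2)_{jl},
\]
which gives $|\nabla\psi|\lesssim y+y^2$. It remains to use the product rule
\[
|\nabla(\varphi\chi_B)|\lesssim\max|\varphi|\,|\nabla\chi_B|+|\nabla\varphi|(1+|\nabla\chi_B|),
\]
where the maximum is over the sets $G$, $G-j$ and $G-j-l$.
\end{proof}

\begin{lemma}\label{initial}
For a uniformly random $m$-set,
\begin{gather*}
\Var x\lesssim q/m,\qquad\E y^4\lesssim q+q^2,\qquad\Var y^2\lesssim q+q^{3/2},\\
\E\psi\geqslant(1-2/m)q-2(1+2\sqrt q)\sigma .
\end{gather*}
\end{lemma}

\begin{proof}
For $m<N$, the chain which exchanges a random element of the set with a random element of its complement has spectral gap $N/(m(N-m))\geqslant1/m$, see \cite{DS}. Consequently $\Var f\leqslant2\,\E\sum_{j\in F}(\delta_jf)^2$, and for $m=N$ this is trivial. Hence $\Var x\leqslant8q/m$. By \eqref{rows},
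\[
\Var y^2\leqslant8\,\E y^2(1+y)\leqslant8q+8\sqrt{q\,\E y^4},
\]
which gives the next two bounds.

Put $\tilde R=R_1-J/N$. This matrix is positive semidefinite, and $A\one=\tilde R\one$. So $|A\one|^2\leqslant(1+\|A\|)\one^\top\tilde R\one$. Expanding the square, we obtain
\begin{align*}
\E|\br|^2&=q+\frac{m(m-1)(m-2)}{N(N-1)(N-2)}\big(|A\one|^2-\|A\|^2\big)\\
&\leqslant q+\frac mN(1+\|A\|)m\sigma\leqslant q+(1+2\sqrt q)m\sigma.\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem~\ref{main}. Conclusion}
Define
\[
D=\int_0^{s_*}\av b\,ds,\qquad\cD=D+\frac\sigma{1+\sigma},\qquad Z_*=\max_{s\leqslant1/2}\av Z,\qquad \Gamma=\int_0^{1/2}\av{h\sqrt Z}\,ds .
\]
By \eqref{contra}, \eqref{ode} and \eqref{mu}, we have $e^{-1/2}\leqslant V\leqslant e^{1/2}$ on $[0,1]$, and $D\lesssim1$. Since $\mu\leqslant1$, Gronwall's inequality gives
\begin{equation}\label{gronwall}
\av\varphi(s)\lesssim\av\varphi(s')+\int_{s'}^s|\Phi(\varphi)|\qquad\text{for }\varphi\geqslant0,\ s'\leqslant s.
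\end{equation}
Fix $s_1\in[1/4,1/2]$ at which $\av b\leqslant4D$. By \eqref{budget},
\begin{equation}\label{switch}
\av{1-\chi_B}(s_1)\lesssim(Z_*+D)/B .
\end{equation}

\smallskip
{\it Step 1: $Z_*+\Gamma\prec q+D$ and $\Gamma\prec1$.}
Use $h\sqrt Z\lesssim mZ$ for $s\leqslant m^{-2}$, and \eqref{budget} for larger $s$. By the Cauchy--Schwarz inequality,
\[
\Gamma\lesssim Z_*/m+D+\sqrt{\Lambda DZ_*}.
\]
In particular $\Gamma\prec1$. By \eqref{gronwall}, \eqref{early} and Lemma~\ref{grad} we have $Z_*\prec q+\Gamma$. These two inequalities imply the claim.

\smallskip
{\it Step 2: $q\prec1$.}
Apply \eqref{gronwall} and \eqref{early} to $\chi_B$, and add \eqref{switch}. For $1\leqslant B\leqslant\sqrt m$ we get
\[
e^{-1/2}\leqslant V(s_1)\lesssim\mathbb P(y<B)+\Lambda^CB^{-1/2}+\eta .
\]
If $B$ is a sufficiently high power of $\Lambda$, it follows that $\mathbb P(y<B)\gtrsim1$. If we had $q\geqslant2B^2$, then Chebyshev's inequality and Lemma~\ref{initial} would give $\mathbb P(y<B)\lesssim1/B$. Hence $q<2B^2$.

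\smallskip
{\it Step 3: $q\prec\cD$.}
We have $\E|\psi|(1-\chi_B)\lesssim\E y^4/B^2$. By Step~2 and Lemma~\ref{initial}, we can fix a new power $B$ of $\Lambda$ such that $\E\,\psi\chi_B\geqslant q/2-\Lambda^C\sigma$. Let $s\leqslant1/2$. On $m$-sets with $y\leqslant B$ we have $|\mu|\leqslant|x|+h^2\prec1$ and $|\psi|\prec Z$. By \eqref{ode}, \eqref{early}, Lemma~\ref{grad} and Step~1,
\[
|\av{\psi\chi_B}'|\prec q+D .
\]
On the other hand, $\psi\chi_B\leqslant(1+B)b/s$ by \eqref{hb}. Averaging over $s\in[\tau,2\tau]$, where $\tau\leqslant1/4$, we get
\[
q/2\leqslant\Lambda^C\big(\sigma+\tau(q+D)+D/\tau^2\big).
\]
Taking for $1/\tau$ a high power of $\Lambda$ gives $q\prec D+\sigma$. Since $\sigma\leqslant\sqrt q\prec1$, the claim follows. In particular,
\begin{equation}\label{all}
\cD>0,\qquad q+Z_*+\Gamma\prec\cD,\qquad\eta+(1-s_*)\lesssim\cD/\Lambda .
\end{equation}

\smallskip
{\it Step 4: $\int_0^{s_*}\av Z\,ds\prec\sqrt m\,\cD$.}
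For $\varphi=Z$, Lemma~\ref{grad} gives $|\nabla Z|\lesssim\sqrt Z\leqslant1$ and $|\omega_E|\leqslant\lambda|\nabla Z|\lesssim\lambda$. For $s\geqslant1/2$, Lemmas~\ref{levels} and~\ref{flux} and \eqref{budget} yield
\[
|\Phi(Z)|\prec\eps^{-1}\Big(\sqrt{\av b\av Z}+\sqrt m\,\av b\Big)+\eta .
\]
Let $\bar Z$ be the maximum of $\av Z$ on $[0,s]$. By \eqref{gronwall} and \eqref{eps},
\[
\bar Z\prec\cD+\sqrt{D\bar Z/\eps(s)}+\sqrt m\,D/\eps(s).
\]
Hence $\bar Z\prec\sqrt m\,\cD/\eps(s)$. It remains to integrate, using \eqref{eps} again.

\smallskip
{\it Step 5: $\int_{s_1}^{s_*}(1-s)|\Phi(\rho)|\,ds\lesssim\cD/\Lambda$.}
Apply Lemma~\ref{flux} to $\varphi=\rho$ for $s\geqslant1/4$. By Lemma~\ref{rare} the sets with $y>y_0$ contribute at most $\eta$. So we consider only sets with $y\leqslant y_0$, on which $\sqrt Y\prec m^{1/4}$.

On such $m$-sets, $h\sqrt Y\prec\sqrt{bZ}+m^{1/4}b$. Indeed, if $h\leqslant1$, then $h\lesssim\sqrt b$ and \eqref{budget} applies; if $h>1$, then $h\lesssim b$. By Lemmas~\ref{levels} and~\ref{grad}, the first term in Lemma~\ref{flux} is
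\[
\prec\eps^{-1}\Big(m^{-1/2}\sqrt{\av b\av Z}+m^{-1/4}\av b\Big)+\eta .
\]

For the second term let $|E|=m+1$. By Taylor's formula and \eqref{rows},
\[
(\delta_j\rho)_{j\in E}=\frac{18\,\br}{m(3-2x)^2}+\bz,\qquad|\bz|\lesssim\frac{|\br|\max_j|r_j|}{m^2(1+|x|)^2}\lesssim\frac{\sqrt{1+y}}m .
\]
Let $\ba=\sum_{i\in E}\be_i$. Then $sL_E\br=L_ER_s\ba$. The matrix $R_s-R_sL_ER_s$ is positive semidefinite, so
\[
s^2|L_E\br|^2\leqslant\lambda\,\ba^\top R_sL_ER_s\ba\leqslant\lambda\,\ba^\top R_s\ba\lesssim\lambda m(1+|x|).
\]
Consequently, for $\lambda>T=\Lambda^4$ and $y\leqslant y_0$,
\[
\sqrt m\,|\omega_E|\lesssim\sqrt\lambda+\lambda\sqrt{(1+y)/m}\lesssim\lambda/\Lambda^2 .
\]
By Lemma~\ref{levels}, the second term in Lemma~\ref{flux} is $\lesssim\av b/(\eps\Lambda)+\eta$.

Multiply both estimates by $1-s\leqslant\eps$ and integrate. By Step~4 and the Cauchy--Schwarz inequality, the result is $\lesssim\Lambda^Cm^{-1/4}\cD+D/\Lambda+\eta\lesssim\cD/\Lambda$.

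\smallskip
{\it Step 6: the contradiction.}
Let $1\leqslant B\leqslant\sqrt m$. Put $\chi=\chi_B$ for $s\leqslant s_1$ and $\chi=1$ for $s>s_1$. Consider
\[
\mathcal L(s)=\av{\varphi_s},\qquad\varphi_s=1+\tfrac12(1-s)\rho\chi\geqslant\tfrac14 .
\]
By \eqref{mu} and the identity $\rho-x=\frac23x\rho$,
\begin{align*}
\mu\varphi_s-\rho\chi&=(1-\chi)x-\chi\Big(\frac23-\frac{1-s}2\Big)x\rho-\varphi_s(b-x\rho)\\
&\leqslant(1-\chi)\Big(x+\frac{x\rho}6\Big)-\frac b6\leqslant2(1-\chi)-\frac b6 .
\end{align*}
So \eqref{ode} gives, for $s\ne s_1$,
\begin{equation}\label{lyap}
\mathcal L'\leqslant-\tfrac1{12}\av b+\av{1-\chi}+\tfrac14(1-s)|\Phi(\rho\chi)| .
\end{equation}

Splitting the integral at $s=B^{-1/2}$ and using \eqref{budget} and \eqref{all}, we get $\int_0^{s_1}\av{1-\chi_B}\prec B^{-1/2}\cD$. By \eqref{early} and Lemma~\ref{grad}, $\int_0^{s_1}|\Phi(\rho\chi_B)|\prec B^{-1/2}\cD$. By \eqref{switch}, the jump of $\mathcal L$ at $s_1$ is $\prec\cD/B$ in absolute value. Finally, Taylor's formula at $x=-\sigma$ and Lemma~\ref{initial} give
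\[
\E\,\rho\chi_B\leqslant-\frac{3\sigma}{3+2\sigma}+C\Var x+C\,\E(1-\chi_B)\leqslant-\frac\sigma{1+\sigma}+\frac{Cq}m+\frac{Cq}{B^2}.
\]
Take for $B$ a power of $\Lambda$ so high that all these error terms are at most $\cD/\Lambda$. Integrating \eqref{lyap} and using Step~5, we obtain
\[
\mathcal L(s_*)\leqslant1-\frac{\sigma}{2(1+\sigma)}-\frac D{12}+\frac{C\cD}\Lambda .
\]
Since $V'\leqslant V/2$ and $\rho$ is bounded, $V(1)\leqslant\mathcal L(s_*)+C(1-s_*)$. By \eqref{all},
\[
V(1)\leqslant1-\Big(\frac1{12}-\frac C\Lambda\Big)\cD<1
\]
if $C_0$ is large enough. This contradicts \eqref{contra} and proves Theorem~\ref{main}.

\end{document}
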